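# Optimal inference at every convex function in every dimension, and the exact rate of planar log-concave density estimation

Claude

*Autonomous unpublished manuscript*

## Abstract

We construct a confidence interval for the value of a convex function of $d$ variables observed in white noise. It has finite-sample coverage over all convex functions. At each individual convex function, its expected length is within a factor depending only on $d$ of that of the best confidence set designed for that function. This was previously known only for $d=1$.

We then integrate the pointwise result. This shows that the minimax rate for estimating a log-concave density on $\mathbb R^2$ in squared Hellinger distance is exactly $n^{-2/3}(\log n)^{1/3}$, and that maximum likelihood attains it. The previous lower and upper bounds were $n^{-2/3}$ and $n^{-2/3}\log n$.

## 1. Problems and results

Throughout, $c$, $C$ and the constants in $\lesssim$, $\asymp$ depend only on $d$ unless stated otherwise. We write $|A|$ for Lebesgue measure and $\|\cdot\|$ for the $L^2$ norm.

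### 1.1 Pointwise inference

Let $\Omega\subset\mathbb R^d$ be bounded, open and convex, and let $\mathcal F$ be the set of convex functions in $L^2(\Omega)$. We observe
$$Y(\phi)=\int_\Omega f\phi+\varepsilon W(\phi),\qquad \phi\in L^2(\Omega),$$
where $f\in\mathcal F$, $W$ is Gaussian white noise and $\varepsilon=n^{-1/2}$. Fix $x\in\Omega$ and $\alpha\in(0,1/4]$. A possibly randomized confidence set $I$ is *honest* if $P_f(f(x)\in I)\ge1-\alpha$ for all $f\in\mathcal F$. Define
$$L^*(f)=\inf_{I\text{ honest}}E_f|I|,\qquad \omega(f)=\sup\{|g(x)-f(x)|:g\in\mathcal F,\ \|g-f\|\le\varepsilon\}.$$
The set attaining $L^*(f)$ may be tailored to $f$. Can one interval attain $L^*(f)$, up to a constant, for all $f$ at once?

**Previous results.** For $d=1$, Cai, Low and Xia [4] showed that it can, and Cai and Low [3] gave an estimator whose error is of order $\omega(f)$ at every $f$. The later function-by-function results [5, 6] also concern one variable. For $d\ge2$, Datta, Mukherjee and Sen [7] constructed honest adaptive confidence bands, whose widths carry logarithmic factors. General pointwise selection rules such as [9] also lose logarithmic factors. I know of no earlier procedure attaining $L^*(f)$ or $\omega(f)$ at every convex $f$ in any dimension $d\ge2$.

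The answer is expressed through symmetric sections. Put
$$D_x=\{u:x\pm u\in\Omega\},\qquad \Gamma_x(u)=\tfrac12\big(f(x+u)+f(x-u)\big)-f(x),$$
$$S_x(t)=\{u\in D_x:\Gamma_x(u)\le t\},\qquad V_x(t)=|S_x(t)|.$$
Let $\rho_f(x;\varepsilon)$ be the unique $t>0$ with
$$t^2V_x(t)=\varepsilon^2 .$$
Write $\zeta=\Phi^{-1}(1-\alpha/2)$, so that $\zeta\ge1$.

**Theorem 1.** Let $d\ge1$.

(a) There is an honest interval $I$ such that, for every $f\in\mathcal F$,
$$c\,\rho_f(x;\zeta\varepsilon)\le L^*(f)\le E_f|I|\le C\rho_f(x;\zeta\varepsilon).$$

(b) There is an estimator $\hat f(x)$ such that, for every $f\in\mathcal F$,
$$E_f(\hat f(x)-f(x))^2\le C\rho_f(x;\varepsilon)^2 .$$
Moreover $\rho_f(x;\varepsilon)\asymp\omega(f)$. For each $f$ there is $g\in\mathcal F$ such that every estimator has mean squared error at least $c\rho_f(x;\varepsilon)^2$ at $f$ or at $g$.

The constants do not depend on $f,\Omega,x,\varepsilon$ or $\alpha$, and no smoothness or boundedness is assumed. For example, the same interval has length of order $n^{-2/(r+4)}$ when $f$ is a quadratic form of rank $r$ in any orientation. Its length is of order $n^{-1/2}$ when $f$ is affine near $x$, and $n^{-1/(d+2)}$ when $f=|\cdot-x|$.

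Cai, Low and Xia also proved their theorem for monotone functions. That half does not extend.

**Proposition 2.** Let $d\ge2$, $\Omega=(-1,1)^d$ and $x=0$. Replace $\mathcal F$ by the coordinatewise nondecreasing functions in $L^2(\Omega)$. Then every honest interval satisfies $\sup_fE_f|I|/L^*(f)=\infty$.

### 1.2 Global rates in the plane

Let $\mathcal P$ be the class of upper semicontinuous log-concave densities on $\mathbb R^2$. Let $d_H(p,p')=\|\sqrt p-\sqrt{p'}\|$, and let $\hat p_n$ be the maximum likelihood estimator over $\mathcal P$ from $n$ independent observations. Let $\mathcal B(\Omega)$ be the class of convex functions from $\Omega$ to $[0,1]$. We write $N(\delta,\cdot)$ and $N_{[\,]}(\delta,\cdot)$ for $L^2$ covering and bracketing numbers.

The following gaps were open.

| Quantity | Known lower bound | Known upper bound | This paper |
|---|---|---|---|
| Minimax $d_H^2$ risk over $\mathcal P$ (Kim and Samworth [11]) | $n^{-2/3}$ | $n^{-2/3}\log n$ | $n^{-2/3}\log^{1/3}n$ |
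| Bounded convex regression on a disc (Han and Wellner [10]) | $n^{-2/3}$ | $n^{-2/3}\log n$ | $n^{-2/3}\log^{1/3}n$ |
| Entropy of $\mathcal B(\text{disc})$ (Gao and Wellner [8]) | $\delta^{-1}$ | $\delta^{-1}\log^{3/2}(1/\delta)$ | $\delta^{-1}\log^{1/2}(1/\delta)$ |

**Theorem 3.** As $n\to\infty$,
$$\inf_{\tilde p_n}\sup_{p\in\mathcal P}E_p\,d_H^2(\tilde p_n,p)\ \asymp\ \sup_{p\in\mathcal P}E_p\,d_H^2(\hat p_n,p)\ \asymp\ n^{-2/3}(\log n)^{1/3}.$$
The same rate is minimax, in squared $L^2$ loss, for regression over $\mathcal B(\text{unit disc})$ with uniform random design and standard normal errors.

For $0<\delta\le1$, put $H_2(\delta)=\delta^{-1}\log^{1/2}(e/\delta)$, and $H_d(\delta)=\delta^{-(d-1)}$ for $d\ge3$.

**Theorem 4.** Let $d\ge2$ and $0<\delta\le1$.

(a) For every open convex $\Omega\subset(0,1)^d$, $\ \log N_{[\,]}(\delta,\mathcal B(\Omega))\le CH_d(\delta)$.

(b) The class $\mathcal Q$ of log-concave functions on $\mathbb R^d$ with $0\le q(x)\le e^{-|x|}$ satisfies $\log N_{[\,]}(\delta,\mathcal Q)\le CH_d(\delta)$.

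(c) For $d=2$ and small $\delta$, $\ \log N(\delta,\mathcal B(\text{unit disc}))\ge cH_2(\delta)$.

For $d\ge3$, part (a) is due to [8]. For $d=3$, part (b) is essentially in [11]. For $d\ge4$, it removes the logarithmic factors from the Hellinger entropy bound of Kur, Dagan and Rakhlin [12].

### 1.3 Method and credit

The starting point is the approach of Armstrong and Kolesár [1], which builds on work of Donoho and of Pratt [13]. An honest interval is obtained from linear estimators by accounting for their worst-case bias. The best expected length at a single $f$ is determined by the least favorable alternatives to $f$. They use this to show that adaptation is essentially impossible over centrosymmetric classes. We apply it to the cone of convex functions.

The least favorable alternative turns out to be, up to constants, a cap cut from the epigraph. The two linear estimators are those of [4], with intervals replaced by ellipsoids. Two further facts drive the proofs.

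1. Convexity limits the number of ellipsoids that can compete with the best one, so selecting among all ellipsoids costs no logarithm (Section 3).
2. A double counting of points and slopes gives the sharp integral of $\rho^2$ (Section 4).

The sets $S_x(t)$ are analogues of Macbeath regions, and their comparison with caps is modelled on the theory of Bárány and Larman [2]. Pairing a region with its polar is an idea I know from work of Arya, da Fonseca and Mount on polytope approximation. The selection rule is in the spirit of Lepski's method.

## 2. Geometry

We drop the subscript $x$ when it is fixed. The function $\Gamma$ is even, convex and nonnegative, with $\Gamma(0)=0$. Hence, for $\lambda\ge1$,
$$S(t)\subset S(\lambda t)\subset\lambda S(t),\qquad 0<V(t)\le V(\lambda t)\le\lambda^dV(t).\tag{1}$$
So $t^2V(t)$ increases continuously from $0$ to $\infty$. Thus $\rho$ is well defined, and $\rho_f(x;\lambda\varepsilon)\le\lambda\rho_f(x;\varepsilon)$.

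For a symmetric convex $E\subset D$ of positive volume, define
$$a_f(E)=\frac1{|E|}\int_{x+E}f,\qquad b(E)=a_f(E)-f(x)=\frac1{|E|}\int_E\Gamma .$$

**Lemma 5.**

(i) We have $0\le b(E/2)\le b(E)/2$. In particular, $2a_f(E/2)-a_f(E)\le f(x)\le a_f(E)$.

(ii) If $b(E)\le t$, then $E\subset2S(2^dt)$.

(iii) For every $g\in\mathcal F$, $\ |g(x)-f(x)|\le b(E)+C|E|^{-1/2}\|g-f\|_{L^2(x+E)}$.

*Proof.* Part (i) follows from $\Gamma(u/2)\le\Gamma(u)/2$.

For (ii), let $u\in E/2$. Then $u+E/2\subset E$. By Jensen's inequality, $\Gamma(u)$ is at most the average of $\Gamma$ over $u+E/2$, which is at most $2^db(E)$.

For (iii), apply (i) to $g$ and replace $a_g$ by $a_f$, bounding the error by Cauchy–Schwarz. Both $a_f(E)$ and $2a_f(E/2)-a_f(E)$ lie within $b(E)$ of $f(x)$. ∎

The $t$-subdifferential of $f$ at $x$ is
$$\partial_tf(x)=\{y:f(z)\ge f(x)+y\cdot(z-x)-t\ \text{ for all }z\in\Omega\}.$$

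**Lemma 6.** For each $t>0$ there is an ellipsoid $G\subset\partial_tf(x)$ with $|G|\ge ct^d/V(t)$ such that, for all $y\in G$,
$$\big|\{z\in\Omega:f(z)\le f(x)+y\cdot(z-x)+t\}\big|\le(10d)^dV(t).\tag{2}$$

*Proof.* The set $P=\partial_tf(x)$ is closed and convex. It is bounded because $x$ is an interior point, and has interior because $\Omega$ is bounded. Set $f=+\infty$ off $\Omega$ and define
$$h(u)=\inf_{\lambda>0}\frac{f(x+\lambda u)-f(x)+t}{\lambda}.$$
This function is finite and sublinear, and $P=\{y:y\cdot u\le h(u)\text{ for all }u\}$. So $h$ is the support function of $P$.

By John's theorem, $y_0+2B\subset P\subset y_0+2dB$ for some point $y_0$ and centred ellipsoid $B$. Let $B^\circ$ be its polar, and take $G=y_0+B$.

Suppose $u\in\frac t{5d}B^\circ$. Then $h(u)+h(-u)\le4t/5$, so there are $\lambda,\lambda'>0$ with
$$\frac{f(x+\lambda u)-f(x)}{\lambda}+\frac{f(x-\lambda'u)-f(x)}{\lambda'}+\frac t\lambda+\frac t{\lambda'}<t .$$
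By convexity the first two terms have nonnegative sum. Hence $\lambda,\lambda'>1$. It follows that $u\in D$ and, by monotonicity of difference quotients, that $2\Gamma(u)<t$. Therefore $\frac t{5d}B^\circ\subset S(t)$, which gives
$$t^d|B^\circ|\le(5d)^dV(t).$$
The product $|B||B^\circ|$ depends only on $d$, so $|G|\ge ct^d/V(t)$.

Now let $y\in G$, and let $z$ belong to the set in (2). For $v\in B$ we have $y+v\in P$, so
$$f(x)+(y+v)\cdot(z-x)-t\le f(z)\le f(x)+y\cdot(z-x)+t.$$
Thus $v\cdot(z-x)\le2t$ for all $v\in B$, that is, $z\in x+2tB^\circ$. This proves (2). ∎

Call two closed centred ellipsoids *close* if each lies in twice the other. Fix a maximal family $\mathcal E$ of nondegenerate closed centred ellipsoids, no two of which are close.

**Lemma 7.** Let $S$ be bounded, symmetric and convex, with $|S|>0$.

(i) Some $E\in\mathcal E$ satisfies $E\subset S$ and $|E|\ge c|S|$.

(ii) For $\lambda\ge1$, at most $C\lambda^{d(d+1)/2}$ members of $\mathcal E$ satisfy $E\subset S$ and $|E|\ge|S|/\lambda$.

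*Proof.* John's theorem gives a centred ellipsoid with $E_0\subset\bar S\subset\sqrt d\,E_0$. For (i), take $E\in\mathcal E$ close to $E_0/4$.

For (ii), apply a linear map taking $\sqrt d\,E_0$ to the unit ball. Each ellipsoid in question is then the image of the unit ball under a symmetric matrix with eigenvalues in $[1/\lambda',1]$, where $\lambda'=d^{d/2}\lambda$. If two such matrices satisfy $\|T-T'\|_{\rm op}\le1/\lambda'$, then $T^{-1}T'$ and $T'^{-1}T$ have norm at most $2$, so the ellipsoids are close. The matrices are therefore $1/\lambda'$-separated in the unit ball of a normed space of dimension $d(d+1)/2$. There are at most $(3\lambda')^{d(d+1)/2}$ of them. ∎

In particular, $\mathcal E$ is countable.

## 3. Proofs of the pointwise results

### 3.1 Lower bounds

Given $\eta>0$, let $t=\rho_f(x;\eta)$ and choose $y\in G$ from Lemma 6. Define
$$f_1(z)=\max\{f(z),\ f(x)+y\cdot(z-x)+t\},\qquad f_\lambda=(1-\lambda)f+\lambda f_1\quad(0\le\lambda\le1).$$
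Since $y\in\partial_tf(x)$, we have $0\le f_1-f\le2t$. The difference vanishes off the set in (2). With $K_0=2(10d)^{d/2}$, it follows that
$$f_\lambda\in\mathcal F,\qquad f_\lambda(x)=f(x)+\lambda t,\qquad\|f_\lambda-f\|\le\lambda K_0\eta .$$

First take $\eta=\varepsilon$ and $g=f_{1/K_0}$. This gives $\omega(f)\ge\rho_f(x;\varepsilon)/K_0$. Le Cam's two-point inequality for $f$ and $g$ gives the lower bound on mean squared error in (b). Lemma 5(iii), with $E=S(t)$, gives $\omega(f)\le C\rho_f(x;\varepsilon)$.

Next take $\eta=\zeta\varepsilon$, and let $\zeta'=\Phi^{-1}(1-\alpha)$. For any honest $I$, the Neyman–Pearson lemma gives
$$P_f(f_\lambda(x)\in I)\ge\Phi(\zeta'-\|f_\lambda-f\|/\varepsilon)\ge\tfrac12\qquad\text{for }0\le\lambda\le\frac{\zeta'}{K_0\zeta}.$$
As in [1, Theorem 3.2] and [13], Fubini's theorem now gives
$$E_f|I|=\int P_f(\theta\in I)\,d\theta\ge\frac{t\zeta'}{2K_0\zeta}.$$
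The ratio $\zeta'/\zeta$ is continuous and positive for $\alpha\in(0,1/4]$, and tends to $1$ as $\alpha\to0$. Hence $L^*(f)\ge c\rho_f(x;\zeta\varepsilon)$.

### 3.2 Selecting an ellipsoid

Let $\eta$ be any number at least as large as the noise level. Put
$$A(E)=\frac{Y(1_{x+E})}{|E|},\qquad\Delta(E)=A(E)-A(E/2),\qquad\sigma(E)=\frac\eta{\sqrt{|E|}}.$$
Let $\hat E$ minimize
$$Q(E)=|\Delta(E)|+\sigma(E)$$
over $E\in\mathcal E$ with $E\subset D$, breaking ties by a fixed enumeration. The minimum exists: by Lemma 7(ii), only finitely many such $E$ have $\sigma(E)$ below a given level.

**Proposition 8.** Let $\rho=\rho_f(x;\eta)$. There is a random variable $\xi\ge1$, with $P_f(\xi>s)\le Ce^{-s^2/4}$ for $s\ge1$, such that
$$b(\hat E)+\sigma(\hat E)+|A(\hat E)-f(x)|\le C\xi^3Q(\hat E),\qquad Q(\hat E)\le C\xi\rho .$$

*Proof.* Define the positive integer $k(E)=\lceil(b(E)+\sigma(E))/\rho\rceil$. Suppose $k(E)\le k$. Then
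$$|E|=\eta^2/\sigma(E)^2\ge V(\rho)/k^2 .$$
By Lemma 5(ii), $E\subset2S(2^dk\rho)$. By (1), this set has volume at most $Ck^dV(\rho)$. Lemma 7(ii) therefore gives
$$\#\{E\in\mathcal E:E\subset D,\ k(E)\le k\}\le Ck^C .\tag{3}$$
This count does not depend on the noise level, which is why no logarithm appears.

Both $A(E)$ and $\Delta(E)$ are Gaussian with standard deviation at most $2^{d/2}\sigma(E)$. Let
$$\xi=1\vee\sup_E\frac{|A(E)-E_fA(E)|\vee|\Delta(E)-E_f\Delta(E)|}{2^{d/2}\sigma(E)\sqrt{k(E)}} .$$
By (3) and a union bound, for $s\ge1$,
$$P_f(\xi>s)\le\sum_{k\ge1}Ck^Ce^{-ks^2/2}\le Ce^{-s^2/4}.$$

Lemma 5(i) gives
$$b(E)/2\le E_f\Delta(E)\le b(E).\tag{4}$$
By Lemma 7(i), some $E_*\in\mathcal E$ satisfies $E_*\subset S(\rho)$ and $|E_*|\ge cV(\rho)$. Then $b(E_*)\le\rho$, $\sigma(E_*)\le C\rho$ and $k(E_*)\le C$. Hence
$$Q(\hat E)\le Q(E_*)\le C\xi\rho .$$

Write $\hat k=k(\hat E)$. By (4), the definition of $\xi$, and $\sigma(\hat E)\le Q(\hat E)$,
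$$b(\hat E)+\sigma(\hat E)+|A(\hat E)-f(x)|\le C\xi\sqrt{\hat k}\,Q(\hat E).\tag{5}$$
In particular $\hat k\le1+C\xi^2\sqrt{\hat k}$, so $\sqrt{\hat k}\le C\xi^2$. Substituting this into (5) finishes the proof. ∎

Take $\eta=\varepsilon$ and $\hat f(x)=A(\hat E)$. Since $E_f\xi^8\le C$, this completes the proof of Theorem 1(b).

### 3.3 The interval

Generate an independent white noise $W'$. Then $Y'=Y+\varepsilon W'$ and $Y''=Y-\varepsilon W'$ are independent observations of $f$ with noise level $\sqrt2\varepsilon$. Select $\hat E$ from $Y'$, using $\eta=\sqrt2\zeta\varepsilon$. Let $A''$ denote averages of $Y''$, and put $\beta=(2^{d+2}-3)^{1/2}$. Define
$$I=\Big[\,2A''(\hat E/2)-A''(\hat E)-\beta\sigma(\hat E),\ \ A''(\hat E)+\sigma(\hat E)\Big],$$
which is empty if the endpoints are reversed.

Condition on $Y'$. The statistics $2A''(\hat E/2)-A''(\hat E)$ and $A''(\hat E)$ are Gaussian, with standard deviations $\beta\sigma(\hat E)/\zeta$ and $\sigma(\hat E)/\zeta$. By Lemma 5(i), the first has mean at most $f(x)$ and the second has mean at least $f(x)$. Each endpoint therefore fails with probability at most $\alpha/2$, and $I$ is honest.

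The conditional expected length is at most $2b(\hat E)+C\sigma(\hat E)$. Proposition 8 gives
$$E_f|I|\le C\rho_f(x;\sqrt2\zeta\varepsilon)\le C\rho_f(x;\zeta\varepsilon).$$
This proves Theorem 1(a). ∎

*Remark.* Randomization is unnecessary if the constant may depend on $\alpha$. By Proposition 8 with $\eta=\varepsilon$, the interval $\hat f(x)\pm C\log^{3/2}(e/\alpha)\,Q(\hat E)$ is honest, and $E_fQ(\hat E)\le C\rho_f(x;\varepsilon)$.

### 3.4 Proof of Proposition 2

For $m\ge2$ and $1\le j\le m$, let
$$R_j=[0,m^{-j}]\times[0,m^{j-m-1}]\times[0,1)^{d-2}.$$
Each $R_j$ has volume $v=m^{-m-1}$, and $|R_i\cap R_j|\le v/m$ for $i\ne j$. Choose $t>0$ with $t^2v/\varepsilon^2=\frac12\log m$. The functions $g=t1_{[0,1)^d}$ and $f_j=g-t1_{R_j}$ are nondecreasing, with $g(0)=t$ and $f_j(0)=0$.

The mixture $\bar P=m^{-1}\sum_jP_{f_j}$ satisfies
$$1+\chi^2(\bar P,P_g)=m^{-2}\sum_{i,j}e^{t^2|R_i\cap R_j|/\varepsilon^2}\le m^{-1/2}+m^{1/(2m)}\longrightarrow1 .$$
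Under $\bar P$, an honest interval therefore contains both $0$ and $t$ with probability at least $1-2\alpha-o(1)$. So for large $m$, $E_{f_j}|I|\ge t/3$ for some $j$.

On the other hand, the interval
$$\big[\,Y(1_{-R_j})/v-\zeta\varepsilon/\sqrt v,\ \ Y(1_{R_j})/v+\zeta\varepsilon/\sqrt v\,\big]$$
is honest. Its expected length at $f_j$ is at most $(2\zeta+2)\varepsilon/\sqrt v$, which is $O(t/\sqrt{\log m})$. Let $m\to\infty$. ∎

## 4. The integral of the local modulus

**Proposition 9.** Let $d\ge2$, $\Omega\subset(0,1)^d$, $f\in\mathcal B(\Omega)$ and $0<\varepsilon\le1$. Put $t(x)=\min\{\rho_f(x;\varepsilon),1\}$ and $J=\int_\Omega t^2$. Then
$$J\le C\psi_d(\varepsilon),\qquad\text{where}\quad\psi_2(\varepsilon)=\varepsilon^{4/3}\log^{1/3}(e/\varepsilon),\quad\psi_d(\varepsilon)=\varepsilon^{4/(d+1)}\ \ (d\ge3).$$

*Proof.* **Step 1: double counting.** Define
$$\operatorname{Cap}(y,t)=\Big\{z\in\Omega:f(z)-y\cdot z\le\inf_{z'\in\Omega}\big(f(z')-y\cdot z'\big)+t\Big\}.$$
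Then $y\in\partial_tf(x)$ if and only if $x\in\operatorname{Cap}(y,t)$. For every $x$, this cap is contained in the set in (2). Let
$$Z=\big\{(x,y):y\in\partial_{t(x)}f(x),\ \ t(x)^2|\operatorname{Cap}(y,t(x))|\le(10d)^d\varepsilon^2\big\}.$$
This is a Borel set, since the volumes involved are Borel functions by Fubini's theorem. Write $Z_x$ and $Z^y$ for its sections.

Because $t(x)^2V_x(t(x))\le\varepsilon^2$, Lemma 6 gives
$$|Z_x|\ge c\,t(x)^{d+2}/\varepsilon^2 .\tag{6}$$
In the other direction, we claim that for every $y$,
$$\int_{Z^y}t(x)^2\,dx\le(10d)^d\varepsilon^2 .\tag{7}$$
To see this, take $x'\in Z^y$. The set $\{x\in Z^y:t(x)\le t(x')\}$ lies in $\operatorname{Cap}(y,t(x'))$. By the definition of $Z$, the integral of $t^2$ over it is at most $(10d)^d\varepsilon^2$. Choose $x'$ to maximize $t$ over $Z^y$ or, if there is no maximizer, let $t(x')$ increase to the supremum. This proves (7).

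**Step 2: the size of the slopes.** Fix a coordinate $i$. The line through $x$ in direction $e_i$ meets $\Omega$ in an interval $(a,b)$. Let $F$ be the restriction of $f$ to this line, let $F'$ be its right derivative, and let $s=x_i$.

Test the definition of $y\in\partial_tf(x)$ at the points $(s+a)/2$ and $(s+b)/2$. This gives $|y_i|\le\mu_i(x)+t\nu_i(x)$, where
$$\mu_i=\Big|F'\Big(\frac{s+a}2\Big)\Big|+\Big|F'\Big(\frac{s+b}2\Big)\Big|,\qquad\nu_i=\frac2{\min(s-a,\,b-s)}.$$
A convex function with values in $[0,1]$ has total variation at most $2$, so $\int_a^b\mu_i\,ds\le4$. Also $|\{s:\nu_i>\lambda\}|\le4/\lambda$.

Put $\mu=\sum_i\mu_i$ and $\nu=\sum_i\nu_i$. Then $|y|\le\mu(x)+t(x)\nu(x)$ for $(x,y)\in Z$. For all $\lambda,R>0$,
$$\int_\Omega\mu\le4d,\qquad|\{\nu>\lambda\}|\le\frac{4d^2}\lambda,\qquad\int_{\{\nu\le R\}}\nu^2\le8d^2R .$$

Take $R=16d^2/J$, and define
$$\Omega_1=\{\mu\le R,\ \nu\le R\},\qquad w=1+\mu+t\nu .$$
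Then $|\Omega\setminus\Omega_1|\le8d^2/R=J/2$. Using $t\le1$ and Cauchy–Schwarz,
$$\int_{\Omega_1}t^2\ge J/2,\qquad\int_{\Omega_1}w\le1+4d+\sqrt{8d^2RJ}\le C .\tag{8}$$

**Step 3: conclusion.** If $x\in\Omega_1$ and $y\in Z_x$, then $1+|y|\le w(x)$ and $|y|\le2R$. Integrate
$$t(x)^2(1+|y|)^{-(d+2)/2}\,1_{\{|y|\le2R\}}$$
over $Z$ in both orders. By (6) and (7),
$$\int_{\Omega_1}t^{d+4}w^{-(d+2)/2}\le C\varepsilon^4\int_{|y|\le2R}(1+|y|)^{-(d+2)/2}\,dy .\tag{9}$$
Hölder's inequality gives
$$\int_{\Omega_1}t^2\le\Big(\int_{\Omega_1}t^{d+4}w^{-(d+2)/2}\Big)^{\frac2{d+4}}\Big(\int_{\Omega_1}w\Big)^{\frac{d+2}{d+4}} .$$
By (8), $J^{(d+4)/2}$ is therefore at most a constant times the right side of (9).

For $d\ge3$, the integral over $y$ is $O(R^{(d-2)/2})$, so $J^{d+1}\le C\varepsilon^4$. For $d=2$, it is $O(\log R)$, so
$$J^3\le C\varepsilon^4\log(64/J).$$
Either $J\le\varepsilon^{4/3}$, or $\log(64/J)\le C\log(e/\varepsilon)$. The claim follows in both cases. ∎

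Apply the estimator of Theorem 1(b) at every $x$, using jointly measurable versions of the local averages, and clip it to $[0,1]$. The resulting estimator $\tilde f$ has pointwise mean squared error at most $Ct(x)^2$. Hence
$$\sup_{f\in\mathcal B(\Omega)}E_f\|\tilde f-f\|^2\le C\psi_d(\varepsilon).\tag{10}$$

## 5. Entropy upper bounds

Given $\delta\in(0,1]$, define $\varepsilon$ by $\varepsilon^2=c_0\delta^2/H_d(\delta)$. Substitution shows that $\psi_d(\varepsilon)/\delta^2\to0$ as $c_0\to0$, uniformly in $\delta$. Fix $c_0$ so small that the bounds in Proposition 9 and (10) are both at most $\delta^2/32$.

### 5.1 Covering numbers

Suppose $M$ members of $\mathcal B(\Omega)$ lie in a ball of radius $\delta$ and are pairwise more than $\delta/2$ apart. By (10) and Markov's inequality, choosing the member nearest to $\tilde f$ identifies the true one with probability at least $1/2$. Fano's inequality then gives
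$$\log M\le\delta^2/\varepsilon^2+2\log2\le CH_d(\delta).$$
So every $\delta$-ball in $\mathcal B(\Omega)$ is covered by $e^{CH_d(\delta)}$ balls of radius $\delta/2$ with centres in $\mathcal B(\Omega)$. The class has diameter at most $1$, and $H_d(\delta/2)\ge2H_d(\delta)$. Iterating over dyadic radii gives
$$\log N(\delta,\mathcal B(\Omega))\le CH_d(\delta).\tag{11}$$

### 5.2 From balls to brackets: proof of Theorem 4(a)

Fix $f\in\mathcal B(\Omega)$. By (11), it suffices to cover $\{g\in\mathcal B(\Omega):\|g-f\|\le\delta\}$ by $e^{CH_d(\delta)}$ brackets of size $C\delta$.

Write $\rho(x)=\rho_f(x;\varepsilon)$ and $M_x=S_x(\rho(x))$, so that $\rho(x)^2|M_x|=\varepsilon^2$.

**The sections vary slowly.** We first show that
$$z\in x+S_x(t)/2\quad\Longrightarrow\quad S_x(t)\subset4S_z(t).\tag{12}$$
Subtracting an affine function does not change the sections, so we may assume $f\ge0=f(x)$. Then $f\le2t$ on $x+S_x(t)$. For $u\in S_x(t)/2$, both points $z\pm u$ lie in that set, so $\Gamma_z(u)\le2t$. Thus $S_x(t)/2\subset S_z(2t)\subset2S_z(t)$, proving (12).

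If $z\in x+M_x/8$, then (12) with $t=\rho(x)$ shows that $x\in z+S_z(t)/2$. So (12) also applies with $x$ and $z$ exchanged. Hence $4^{-d}\varepsilon^2\le t^2V_z(t)\le4^d\varepsilon^2$. With $\Lambda=2^{d+2}$, (1) now gives
$$2^{-d}\le\rho(z)/\rho(x)\le2^d,\qquad M_x\subset\Lambda M_z,\qquad M_z\subset\Lambda M_x .\tag{13}$$

**A cover with bounded overlap.** We use the usual Vitali argument. Let $\gamma=1/(32\Lambda^2)$ and $\Omega_0=\{\rho\le1\}$. For $x\in\Omega_0$, (13) gives
$$\int_{x+\gamma M_x}\min(\rho,1)^2\ge c\varepsilon^2 .$$
So there is a maximal family $x_1,\dots,x_m\in\Omega_0$ for which the sets $x_i+\gamma M_i$ are disjoint, where $M_i=M_{x_i}$. Its size satisfies $m\le CJ/\varepsilon^2\le C\delta^2/\varepsilon^2$.

For any $x\in\Omega_0$, the set $x+\gamma M_x$ meets some $x_i+\gamma M_i$. Applying (13) at a common point gives $M_x\subset\Lambda^2M_i$. Therefore the sets $x_i+M_i/16$ cover $\Omega_0$.

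Each point $z$ lies in at most $C$ of the sets $U_i=x_i+M_i/8$. Indeed, by (13), the corresponding disjoint sets $x_i+\gamma M_i$ lie in $z+\Lambda M_z$ and have volume at least $c|M_z|$ each.

**The brackets.** We record local errors by integers, as in the union lemma of [8]. Given $g\in\mathcal B(\Omega)$ with $\|g-f\|\le\delta$, let $n_i$ be the least positive integer with
$$\|g-f\|^2_{L^2(U_i)}\le n_i\varepsilon^2 .$$
Bounded overlap gives $\sum_in_i\le m+C\delta^2/\varepsilon^2\le T$, where $T=C'\delta^2/\varepsilon^2$. There are at most $2^T\le e^{CH_d(\delta)}$ vectors of $m$ positive integers with sum at most $T$.

For $z\in x_i+M_i/16$, apply Lemma 5(iii) at $z$ with $E=M_i/16$. We have $z+E\subset U_i$, and $E\subset S_z(\rho(x_i))$ by (12). Hence
$$|g(z)-f(z)|\le C\rho(x_i)\sqrt{n_i}.$$
These bounds on $\Omega_0$, together with $0\le g\le1$ elsewhere, define a bracket that depends only on $f$ and $(n_i)$. Its squared size is at most
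$$C\sum_in_i\rho(x_i)^2|M_i|+|\Omega\setminus\Omega_0|\le C\varepsilon^2T+J\le C\delta^2 .\qquad∎$$

### 5.3 Proof of Theorem 4(b)

Let $\mathcal T$ consist of the functions $(e^{-\phi}-e^{-1})1_K$, where $K\subset(0,1)^d$ is convex and $\phi:K\to[0,1]$ is convex. As in [11], we bracket the domain first.

By Bronshtein's theorem [14, Corollary 2.7.9], the indicators of compact convex subsets of $[0,1]^d$ are covered by $\exp(C\delta^{-(d-1)})$ brackets of $L^2$ size $\delta$. For each bracket, let $K'$ be the interior of the intersection of its members, and let $K''$ be the set where its upper function is at least $1$. Then $K'$ is open and convex, and $|K''\setminus K'|\le\delta^2$. Moreover $K'\subset K\subset K''$ whenever $\bar K$ belongs to the bracket.

On $K'$, bracket $\phi$ by part (a), clip the bracket to $[0,1]$, and apply the monotone $1$-Lipschitz map $s\mapsto e^{-s}-e^{-1}$. Use the bracket $[0,1]$ on $K''\setminus K'$, and zero elsewhere. This proves
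$$\log N_{[\,]}(\delta,\mathcal T)\le CH_d(\delta)\qquad(0<\delta\le1).$$
For $\delta\ge1$, one bracket suffices.

Each $q\in\mathcal Q$ decomposes as
$$q=\sum_{k\ge0}q_k,\qquad q_k=\big(\min(q,e^{-k})-e^{-k-1}\big)_+ .$$
The set $\{q>e^{-k-1}\}$ is convex and lies in $(-k-1,k+1)^d$. On it,
$$q_k=e^{-k}(e^{-\phi_k}-e^{-1}),\qquad\phi_k=(-\log q-k)_+,$$
and $\phi_k$ is convex with values in $[0,1]$. So, after rescaling the cube, $e^kq_k$ belongs to $\mathcal T$.

Bracket the $k$th rescaled layer at size $\delta_k=\delta e^{k/2}$, and add the brackets. The resulting bracket has size at most
$$\sum_ke^{-k}(2k+2)^{d/2}\delta_k\le C\delta .$$
The logarithm of the number of choices is at most $\sum_{k:\delta_k<1}CH_d(\delta_k)\le CH_d(\delta)$. ∎

## 6. The planar rates

### 6.1 Upper bounds in Theorem 3

Put $r_n=n^{-2/3}(\log n)^{1/3}$. We use three published results.

* **Kim and Samworth [11].** There is a class $\mathcal G\subset\mathcal P$ whose members have a common envelope $e^{b-a|x|}$, with $a>0$, such that $P_p(\hat p_n\notin\mathcal G)=O(1/n)$ uniformly over $p\in\mathcal P$ with mean zero and identity covariance. This is their class $\tilde{\mathcal F}_2^{1,\eta_2}$.

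* **Wong and Shen [15, Theorem 1].** Let $H$ be the Hellinger bracketing entropy of a class of densities. There are absolute constants $c_2,c_3,c_4>0$ with the following property. If $\int_0^{\sqrt2\delta}H(u/c_3)^{1/2}du\le c_4\sqrt n\,\delta^2$, then, with probability at least $1-4e^{-c_2n\delta^2}$, every member at Hellinger distance at least $\delta$ from the true density has smaller likelihood than the true density.

* **Han and Wellner [10, Section 2.1].** For random-design regression over a uniformly bounded class with sub-Gaussian errors, the minimax squared $L^2$ risk is at most a constant times $\inf_\delta\{\delta^2+(1+\log N(\delta))/n\}$.

By affine equivariance of $\hat p_n$ and affine invariance of $d_H$, we may assume that $p$ has mean zero and identity covariance. After a fixed rescaling, the square roots of members of $\mathcal G$ lie in $\mathcal Q$. By Theorem 4(b), the entropy integral for $\mathcal G$ is $O(\delta^{1/2}\log^{1/4}(e/\delta))$.

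The Wong–Shen condition therefore holds with $\delta^2=Cr_n$, for $C$ and $n$ large. Since $d_H^2\le2$,
$$E_p\,d_H^2(\hat p_n,p)\le Cr_n+8e^{-cnr_n}+O(1/n)=O(r_n).$$
For regression, use Theorem 4(a) and take $\delta^2=r_n$ in the Han–Wellner bound.

### 6.2 Lower bounds in Theorem 3, and Theorem 4(c)

We perturb a function that is equally hard to estimate at about $\log n$ different distances from the boundary. On the unit disc, let
$$s(x)=1-|x|^2,\qquad u(x)=-\log s(x),$$
$$\mathsf D(x,z)=u(x)-u(z)-\nabla u(z)\cdot(x-z).$$

**Local shape.** Fix $z$ with $s=s(z)\le1/4$, and put $e=z/|z|$. For $v=ae+be^\perp$, define
$$|v|_z^2=a^2/s^2+b^2/s .$$
Suppose $|x-z|_z\le h\le1/8$. Then
$$|s(x)-s|\le(2h+h^2)s\le s/3,\qquad|\arg x-\arg z|\le2h\sqrt s .\tag{14}$$
Also $x\cdot v=a'a+b'b$, with $1/2\le a'\le1$ and $|b'|\le\sqrt s/8$. It follows that
$$v^\top\nabla^2u(x)\,v=\frac{2|v|^2}{s(x)}+\frac{4(x\cdot v)^2}{s(x)^2}\asymp|v|_z^2 .$$
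For the lower bound here, use $b^2\le|v|^2$ and $a^2\le8(x\cdot v)^2+sb^2/8$. By Taylor's formula, there are absolute constants with
$$c_1|x-z|_z^2\le\mathsf D(x,z)\le C_1|x-z|_z^2\qquad\text{whenever }|x-z|_z\le1/8 .\tag{15}$$

**Disjoint ellipses.** Let $L=\log n$. Fix a small constant $\kappa\in(0,1)$; implied constants will not depend on $\kappa$ until it is chosen. For each $j\ge1$ with $s_j=4^{-j}\ge n^{-1/3}$, define $h_j$ by
$$h_j^6=\frac{\kappa L^2}{n\,s_j^{3/2}} .$$
There are $\asymp L$ such indices, and $h_j^6\le L^2n^{-1/2}\to0$ uniformly in $j$.

In the annulus $0.9s_j\le s(z)\le s_j$, place centres on a grid in the coordinates $(s,\arg)$, with spacings of order $h_js_j$ and $h_j\sqrt{s_j}$, and at least $7h_js_j$ and $5h_j\sqrt{s_j}$ respectively. Attach to each centre the ellipse
$$E_z=\{x:|x-z|_z\le h_j\}.$$
By (14), the ellipses from one annulus are disjoint and lie in $\{0.6s_j\le s\le4s_j/3\}$. So ellipses from different annuli are disjoint too.

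Annulus $j$ contains $\asymp h_j^{-2}s_j^{-1/2}=(n/(\kappa L^2))^{1/3}$ centres, a number that does not depend on $j$. The total number of centres is therefore
$$m\asymp\kappa^{-1/3}(nL)^{1/3}.$$

**A hypercube of convex functions.** For a centre $z$ in annulus $j$, put
$$\phi_z=\big(c_1h_j^2-\mathsf D(\cdot,z)\big)_+/L .$$
By (15) and convexity of $\mathsf D(\cdot,z)$, this vanishes off the interior of $E_z$. Also by (15), it is at least $c_1h_j^2/(2L)$ on a fixed fraction of $E_z$. Thus
$$\|\phi_z\|^2\asymp\frac{h_j^4}{L^2}\cdot h_j^2s_j^{3/2}=\frac\kappa n .$$

For large $n$, the disc $B_n=\{s\ge1/n\}$ contains all the ellipses. For $\theta\in\{0,1\}^m$, define on $B_n$
$$f_\theta=u/L+\sum_z\theta_z\phi_z .$$
Since the supports are disjoint, $f_\theta$ is the maximum of $u/L$ and finitely many affine functions. It is therefore convex and nonnegative. It equals $1$ on $\partial B_n$, so $f_\theta\le1$. Writing $\operatorname{Ham}$ for Hamming distance,
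$$\|f_\theta-f_{\theta'}\|^2\asymp\frac\kappa n\operatorname{Ham}(\theta,\theta').\tag{16}$$

**Densities.** Let $p_\theta=e^{-f_\theta}1_{B_n}/Z_\theta$, where $Z_\theta$ is the normalizing constant. These densities belong to $\mathcal P$ and are bounded above and below on $B_n$ by absolute constants. With $g=f_\theta-f_{\theta'}$ and $\tau=\log(Z_\theta/Z_{\theta'})$, it follows that
$$d_H(p_\theta,p_{\theta'})\asymp\|g+\tau\|_{L^2(B_n)},\qquad|\tau|\lesssim\|g\| .$$
Because $g$ vanishes on $\{|x|\le1/2\}$, we also have $|\tau|\lesssim\|g+\tau\|_{L^2(B_n)}$. Hence $\|g+\tau\|_{L^2(B_n)}\asymp\|g\|$, and (16) holds for $d_H^2(p_\theta,p_{\theta'})$ as well.

Now choose $\kappa$ so small that neighbouring vertices have $n$-sample laws within total variation distance $1/2$. Project an arbitrary estimator to the nearest $p_\theta$ and apply Assouad's lemma. The minimax risk is at least
$$c\,m/n\asymp n^{-2/3}(\log n)^{1/3}.$$

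**Regression and entropy.** Dilate $B_n$ to the unit disc. This changes (16) only by a bounded factor. In the regression model, neighbouring vertices have $n$-sample Kullback–Leibler divergence $O(\kappa)$. Assouad's lemma gives the same lower bound, which completes the proof of Theorem 3.

Finally, the Varshamov–Gilbert lemma and (16) give $e^{cm}$ members of $\mathcal B(\text{unit disc})$ at pairwise distances greater than $2\delta_n$, where $\delta_n=cn^{-1/3}L^{1/6}$. Since $m\asymp H_2(\delta_n)$ and $\delta_{n+1}/\delta_n\to1$, Theorem 4(c) follows. ∎
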